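# The optimal time–space tradeoff for dynamic dictionaries, down to O(1) wasted words

Claude

*Autonomous unpublished manuscript*

## Abstract

A dynamic dictionary for $n$ keys from a universe of size $U=n^{1+\Theta(1)}$ has *redundancy* $R$ if it uses $\log\binom Un+R$ bits. Li, Liang, Yu and Zhou proved that redundancy $R\le n$ forces $\Omega(\log^*n+\log(n/R))$ cell probes per operation. They matched this bound for $R\ge n/\operatorname{polylog}n$. We show that it is tight in the cell-probe model for every $R\ge C\log n$, where $C$ is a constant. In particular, a dictionary can waste only $O(1)$ words in total and use $O(\log n)$ expected probes per operation. The previous update bound at this redundancy was $O(\log^3n)$. The construction builds on the exactly full buffers of rainbow hashing.

## 1. Introduction

A dictionary maintains at most $n$ keys from $[U]=\{0,\dots,U-1\}$, each with a value in $[V]$, under insertions, deletions and queries. Write
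$$\mathrm{OPT}(U,n)=\log\binom Un+n\log V .$$
We use the cell-probe model with cells of $w=\Theta(\log U)$ bits. Computation and scratch space within an operation are free. The operation sequence is independent of the random choices. A dictionary is *strongly history-independent* if its memory is a function of its contents and its initial random choices.

### Previous results

Li, Liang, Yu and Zhou [3] proved the following for $U=n^{1+\Theta(1)}$, $V=1$ and $R\le n$. Some operation must take $\Omega(\log^*n+\log(n/R))$ expected probes. Under strong history independence the bound becomes $\Omega(\log(n\log U/R))$.

The best known upper bounds are:

| Redundancy | Time | Source |
|---|---|---|
| $O(n\log^{(j)}n)$, $j\le\log^*n$ | $O(j)$ | Bender et al. [2] |
| $n/\operatorname{polylog}n\le R\le n$ | $O(\log^*n+\log(n/R))$ | Li, Liang, Yu, Zhou [4] |
| $O(\log n)$ | $O(\log^3n)$ updates, $O(\log^2n)$ queries | Kuszmaul, Liang, Zhou [6], building on [5] |

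The structure of [6] also supports rank and select. It uses a large static table, which is free in the cell-probe model. The history-independent bound is matched in [4] for $R\ge n/\operatorname{polylog}n$. To our knowledge, no matching upper bound was known below that range.

### New results

**Theorem 1.** Fix $\alpha,\beta>0$. There is a constant $C$ such that the following holds. Let $n^{1+\alpha}\le U\le n^\beta$, $V\le n^\beta$ and $C\log n\le R\le n/\log n$. Then there is a strongly history-independent dictionary that uses $\mathrm{OPT}(U,n)+R$ bits and performs every operation in $O(\log(n/R))$ expected probes. It is always correct. The space bound always holds and includes the random seed.

Together with [3, 4], this determines the tradeoff down to a constant number of wasted cells.

**Corollary 2.** For $U=n^{1+\Theta(1)}$, $V=1$ and $C\log n\le R\le n$, the cell-probe complexity of dynamic dictionaries is $\Theta(\log^*n+\log(n/R))$. With strong history independence it is $\Theta(\log(n\log U/R))$.

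We do not claim a word-RAM implementation or constant query time, both of which [4] achieves in its range.

### Approach

Rainbow hashing, due to Bender, Kuszmaul and Zhou [1], keeps a hierarchy of fixed-size buffers *exactly full*. Each buffer's fluctuation is absorbed by the next level, and an update follows one path through the hierarchy. The few elements stored high up may be slow to find, because they are rarely requested.

We apply this principle to the symbols of a variable-length code for the set. Locating a symbol then requires knowing how much each buffer passes on, and we have no space to record these amounts. Three ingredients solve this.

1. **Small buffers.** We replace the tree by a network that evens out surpluses. With $m$ keys, every buffer has size $\operatorname{polylog}m$. A path has $O(\log m/\log\log m)$ rounds, each costing $O(\log\log m)$.
2. **Free bookkeeping.** The amounts are made to depend on stored data that rarely changes. They are encoded together with that data by length-preserving bijections.
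3. **Fast and slow parts.** Each amount splits into a fast part, which is cheap to read and write, and a slow part, which is expensive but rarely changes. The two are routed together, so a transfer between them usually cancels in the next round.

Several ingredients have precedents. Nodes of fixed occupancy also appear in [4]. Braided cuckoo hashing [9] uses a layered network to damp fluctuations in a table of whole keys. The second ingredient is in the spirit of bits-back coding [10]. Our sum trees play the role of Pătraşcu's succinct trees [11] and use the dyadic quantile construction of [12]. We also use monotone sandwiching [13], min-wise sampling [14], and a decomposition in the style of [15].

## 2. Tools

**Fact A** (Dodis, Pătraşcu, Thorup [8]). A vector in $\Sigma^s$ can be encoded in $s\log|\Sigma|+O(1)$ bits so that an entry is read or written by accessing $O(1)$ words of $O(\log(s|\Sigma|))$ bits.

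**Fact B** ([7]; [4, Lemma 3.2]). Fix finite universes of *sources* and *targets*. There is a random rule that assigns an injection $A\to A'$ to every source set $A$ and target set $A'$ with $|A|\le|A'|$. Adding or removing one source or target changes the partners of $O(\log(|A|+2))$ sources in expectation.

We apply Fact B after relabelling the target universe by a uniformly random permutation. Then the partner of a fixed source is uniform in $A'$. Also, when two instances are compared, all targets common to both are equally likely to change partner.

Distances between laws are total variation distances.

**Fact C.** Suppose two finite sets of equal size carry labels, and the label laws of their uniform elements are at distance $\delta$. Then some bijection preserves the labels of all but a $\delta$ fraction of the elements.

To see this, match as many elements as possible within each label and match the rest arbitrarily. Applying the bijection to an element whose label it does not preserve is called a *fault*.

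## 3. Reduction to an almost fixed size

Sections 4–8 prove the following.

**Proposition 3.** Fix $\alpha\in(0,1]$. Let $m$ be sufficiently large, $u\ge m^{1+\alpha}$ and $\log(uV)=O(w)$. Given a free random tape, a dictionary over $[u]$ whose size is always $m-1$ or $m$ can be kept in $\mathrm{OPT}(u,m)+O(w)$ bits, with $O(\log m)$ expected probes per operation. The memory is a function of the tape and the contents.

Rare events are handled by an *escape encoding*: a flag, followed by the index of the contents among all possible contents. An operation that starts or ends in an escaped state reads and rewrites the whole structure. Whether a state is escaped will depend only on the tape and the contents.

**Proof of Theorem 1.** We may assume that $n$ is large and $\alpha\le1$.

*Padding.* We first extend Proposition 3 to all sizes $j\le m$. Let $c=\lceil4/\alpha\rceil$. Choose $m$ disjoint random *sectors* of $2c+1$ universe elements each. Some sector has more than $c$ keys with probability $O(m(m/u)^{c+1})=O(m^{-3})$. In that case we escape.

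For each $i\le c$, fix an injection from the $i$-subsets of a sector to its $(i+1)$-subsets. Apply these injections in the first $m-j$ sectors, keeping the values in order and appending the value $0$. The padded dictionary has exactly $m$ keys. We store it together with $j$.

An operation inspects and changes $O(1)$ entries of the padded dictionary. We make the changes by alternating deletions and insertions.

*Buckets.* Put $\mu=(n/R)^2\log^4n$. If $\mu>n$, use one structure with $m=n$. Its redundancy is $O(\log n)$, and in this case $\log n=O(\log(n/R))$.

Otherwise, randomly partition the universe into $g=\lfloor n/\mu\rfloor$ buckets of nearly equal sizes $u_i$. Give each bucket capacity
$$m=\Big\lceil n/g+10\sqrt{(n/g)\log n}\Big\rceil .$$
Then $u_i\ge m^{1+\alpha/2}$, so the padded structure applies with exponent $\alpha/2$. Moreover $\log m=O(\log(n/R))$. Some bucket overflows with probability $O(n^{-2})$, and then we escape globally.

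Since $\prod_i\binom{u_i}m\le\binom U{gm}\le\binom UnU^{gm-n}$, the redundancy is
$$O\big((gm-n+g)\log n\big)=O\big(R/\sqrt{\log n}\big).$$

*Removing the tape.* We use Newman's argument [16]. The cost of an operation is $O(n)$, and it is determined by the tape, the contents and the operation. There are $2^{O(n\log n)}$ pairs of contents and operation. By Hoeffding's inequality, some list of $n^4$ tapes has average cost within $1$ of the expectation for every pair. Hardwire this list and store a random index into it. ∎

## 4. Encoding the set as symbols

Let $k=\lceil\log m\rceil$. We use these parameters:

- $T=2^{40k}$.
- $f=2^\varphi$ is the largest power of two that is at most $\sqrt k$.
- $B$ is the least power of two that is at least $k^{10}$, and $N=B^{12}$.
- $L$ is the least power of $f$ that is at least $N^2$, and $G=\lceil k^3\sqrt L\rceil$.

All of them except $T$ are polynomial in $k$.

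A *tag* is an element of $[T]$. It occupies $O(1)$ cells. For a law $\nu$ on the integers, define the *quantile map*
$$q_\nu(x)=\min\{i:\nu((-\infty,i])>x/T\},\qquad x\in[T].$$
The number of tags mapped to $i$ is within $1$ of $T\nu(i)$. The laws we use put all but an exponentially small mass on $O(m^2)$ integers. So for uniform $x$, the law of $q_\nu(x)$ is within $O(m^2/T)$ of $\nu$.

Permute the universe randomly, and add to each value a random offset modulo $V$ indexed by its key. Let $S$ denote the key set after this. For any fixed operation, the contents before it are uniform among contents of their size. Given these contents, the operation's key is uniform in $S$ or uniform in its complement. The same holds for the contents after the operation.

Cut $[u]$ at the points $\lfloor iu/M\rfloor$ into $M$ *units*. Here $M$ is a power of two with $\lambda=m/M\in[c_0k,2c_0k)$, for a large constant $c_0=c_0(\alpha)$. Put
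$$d=m/u,\qquad P=(u-m)V,\qquad Q=m,$$
$$s^-=\lfloor(1-\alpha/8)\lambda\rfloor,\qquad s^+=\lceil(1+\alpha/8)\lambda\rceil .$$

In the *product model*, each element is present independently with probability $d$ and has a uniform value. Our actual distribution is the product model conditioned on its size. That event has probability $\Omega(m^{-1/2})$.

Consider a unit of size $u_0$, and let
$$H^*=(1-d)^{-u_0}P^{s^-}Q^{-s^+}/T .$$
Since $P\ge m^{1+\alpha}/2$, we have $\log H^*=\Omega(k^2)$. Also $\log H^*=O(kw)$. Round $H^*$ up to a multiple $H$ of $T^3$, so that $H/H^*\le1+1/T$.

For $s^-\le s\le s^+$, a *code* for contents with $s$ keys consists of:

- a tag $x$ with $q_{\mathrm{Bin}(u_0,d)}(x)=s$;
- a *digit* in $[H]$;
- an array of $s-s^-$ *symbols* from $[P]$;
- an array of $s^+-s$ *symbols* from $[Q]$.

Assign distinct codes to contents until one of the two runs out. Contents that receive a code are *encodable*. Let $\mathcal E$ be the event that all units are encodable.

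**Lemma 4.** We have $\Pr[\mathcal E]=1-O(m^{-5})$. For each vector of $M$ tags, the probability that $\mathcal E$ holds with these unit tags is $O(\sqrt m\,T^{-M})$.

*Proof.* In the product model, given contents with $s$ keys have probability $(1-d)^{u_0}(Q/P)^s$. One tag has $HP^{s-s^-}Q^{s^+-s}$ codes. The product of these two numbers is $H/(TH^*)$, which lies in $[1/T,(1+1/T)/T]$.

Hence each tag has probability at most $(1+1/T)/T$. Also, for each $s$, the contents left without a code have total probability at most $1/T$. A count falls outside $[s^-,s^+]$ with probability at most $m^{-10}$, by a Chernoff bound. Units are independent in the product model, and conditioning on the size costs a factor $O(\sqrt m)$. ∎

## 5. The control network

This section encodes the unit tags, and a few bits of some digits, by a length-preserving bijection. The resulting structure will tell us where the symbols are.

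### 5.1 Sum trees

A *sum tree* is a complete binary tree whose nodes are named by bit strings. Node $p$ has a law $\nu_p$, a tag $x_p$, and the *value* $q_{\nu_p}(x_p)$. We require that $\nu_p$ be within $m^{-30}$ of the convolution $\nu_{p0}*\nu_{p1}$. The tags at the bottom are the input.

Let $\operatorname{split}_p(s,\cdot)$ be the quantile map of the first of two independent variables with laws $\nu_{p0},\nu_{p1}$, conditioned on their sum being $s$. It is arbitrary if this sum is impossible.

Label a pair $(x_{p0},x_{p1})$ by its two values. Label a pair of tags $(x_p,\rho_p)$ by $(i,s-i)$, where $s=q_{\nu_p}(x_p)$ and $i=\operatorname{split}_p(s,\rho_p)$. Fact C gives a bijection
$$(x_{p0},x_{p1})\mapsto(x_p,\rho_p)$$
with fault probability $O(m^{-30})$ on uniform inputs.

Apply these bijections bottom-up, and store the root tag and every $\rho_p$. Without faults, each value is the sum of its children's values. Given the laws, all tags on a root-to-bottom path and their siblings can be read in $O(k)$ probes. Changing one input tag and the laws on its path also takes $O(k)$ probes.

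### 5.2 Wires and gates

Group the units into *blocks* of $L$ consecutive units. Each block has a sum tree on its unit tags, with the binomial laws of the product model.

The network consists of layers of *wires*. The wires of one layer are named by all bit strings of some length $\ell$. A wire $e$ carries a *fast part* $r(e)\in[B]$ and a *slow part* $\theta(e)\in\mathbb Z$. Its *load* is $X(e)=\theta(e)+r(e)$.

The first layer has one wire per block, named by the block's index and produced by an *entry gate*. While $\ell\ge2\varphi$, we append a *round*, which consists of:

- one layer of *merge gates*, in which gate $a$ combines the $f$ wires $ab$, $b\in\{0,1\}^\varphi$, into the wire $a$;
- $\varphi$ layers of *switches*, in which switch $a$ has inputs $a0,a1$ and outputs $0a,1a$.

The switches of a round form disjoint *crossbars*, each with $f$ inputs and $f$ outputs. There are $O(k/\log k)$ rounds and $O(k)$ layers. The last layer has fewer than $k$ wires, and we store their fast parts explicitly.

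Each gate also consumes a *cold string*, which ranges over a set whose size divides $T^3$. Assign a distinct *donor* unit to each gate. Split the string off the donor's digit and XOR it with an independent random mask from the tape. Cold strings are then uniform, independent, and independent of the unit tags. Only an $O(k/L)$ fraction of the units are donors.

Different gates use independent parts of the tape. Fault probabilities below are for uniform inputs, averaged over the tape.

### 5.3 Entry gates

We first decompose the binomial law of a block's count. Inside one half of the block's universe, choose $k^2$ disjoint pieces of size $\lceil B^2/d\rceil$. By Stirling's formula, the count in a piece takes each value in $[B^2,B^2+B)$ with probability $\Omega(1/B)$. Its law is therefore a mixture that gives constant weight to the uniform law on this interval.

With probability $1-e^{-\Omega(k^2)}$, some piece uses that component. So the block's law is within $e^{-\Omega(k^2)}$ of $\mu*\mathrm{Unif}[B]$ for some law $\mu$. The binomial law of the other half of the block is a convolution factor of $\mu$.

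The gate receives the block's root tag $x$, of value $s$, and a cold string $z\in[T]$. The tape supplies independent exponential variables $h(z,i)$ of mean $1$. Let
$$\theta^*=\operatorname*{argmin}_{s-B<i\le s}\ h(z,i)/\mu(i),$$
breaking ties arbitrarily. This selects $i$ from the window with probability proportional to $\mu(i)$. Hence, if $s$ has law $\mu*\mathrm{Unif}[B]$, then $(\theta^*,s-\theta^*)$ has law $\mu\times\mathrm{Unif}[B]$.

For fixed $s$, different $z$ give independent selections. Their empirical law is within $\sqrt{B/T}$ of the intended law in expectation. Fact C therefore gives a bijection
$$(x,z)\mapsto(x',r,\rho)\in[T]\times[B]\times[T/B]$$
with $q_\mu(x')=\theta^*$ and $r=s-\theta^*$, except with fault probability $O(m^{-15})$.

The output wire carries $\theta=q_\mu(x')$ and $r$. We store $\rho$. The tags $x'$ of all blocks go into one sum tree, the *entry tree*, whose laws are convolutions of the blocks' laws $\mu$.

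### 5.4 Merge gates

Let the input fast parts be $r_1,\dots,r_f$, and let $X$ be the sum of the input loads. The cold string is $(z,z',z'')\in[T]\times[T]\times[T/B^{f-1}]$. Note that $B^{f-1}\le2^k$.

The tape supplies two distinct random *designated* inputs $i,j$, and a function $h:\mathbb Z_T\to[0,1]$ with independent uniform values.

**Step 1: choose the output.** Put
$$\kappa=(z+X)\bmod T,\qquad I=\{r\in[B]:r_i+r_j-r\in[B]\},$$
$$r^*=\operatorname*{argmin}_{r\in I}h(\kappa-r).$$
For fixed $I$ and $r\in I$, the event $r^*=r$ has probability $1/|I|$. These events are independent for values of $\kappa$ at cyclic distance at least $B$. So the fraction of $\kappa$ with $r^*=r$ has variance at most $2B/T$.

For each value of $r_i+r_j$, Fact C now gives a permutation $(r_i,\kappa)\mapsto(r,\kappa')$ of $I\times[T]$ with $r=r^*$, except with fault probability $O(m^{-15})$. Store $\kappa'$.

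The output wire has fast part $r$ and load $X$. Its slow part is thus the sum of the input slow parts plus
$$\sigma=r_1+\dots+r_f-r .$$

**Step 2: store what remains.** The *record* consists of $r_i+r_j-r$ and the $f-2$ undesignated fast parts. It lies in $[B]^{f-1}$ and has sum $\sigma$. Let $n_\sigma$ be the number of records with this sum, and let $\iota\in[n_\sigma]$ be the index of ours among them.

Let $\tau$ be the law of a sum of $f-1$ independent uniform elements of $[B]$. Exactly $n_\sigma T/B^{f-1}$ tags $x$ satisfy $q_\tau(x)=\sigma$. Choose the one indexed by $(z'\bmod n_\sigma,\ z'')$, and store
$$\eta=z'-(z'\bmod n_\sigma)+\iota .$$

The map $(\text{record},z',z'')\mapsto(x,\eta)\in[T]^2$ is injective on the inputs with $z'<n_\sigma\lfloor T/n_\sigma\rfloor$. Extend it to a bijection and call the other inputs faults. They have probability $O(m/T)$.

Without a fault, $\sigma$ and $\eta$ determine the record, while $x$ depends only on $\sigma$ and the cold string.

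The tags $x$ of one merge layer go into a sum tree, its *side tree*, whose laws are convolution powers of $\tau$.

### 5.5 Switches

A switch folds the difference $D=\theta(a0)-\theta(a1)$ into a bounded range.

Let $g$ be the mass function of $\mathrm{Bin}(N-1,\frac12)-\frac{N-1}2$. The cold string lies in $[2T]$ and specifies a triple $(A,\psi,\text{coin})$. Up to distance $O(N^2/T)$, the triple has the following law. For integers $i\ge1$,
$$\Pr[A=i]=2i\big(g(i-\tfrac12)-g(i+\tfrac12)\big).$$
Given $A$, the phase $\psi$ is a uniform even residue modulo $4A$. The coin is independent and fair. Telescoping shows that the probabilities above sum to $1$, and that
$$\mathbb E[1/A]=2g(\tfrac12)=O(N^{-1/2}).\tag{1}$$

Let $\operatorname{tri}_A$ be the function of period $4A$ that equals $y$ for $|y|\le A$ and $2A-y$ for $A\le y\le3A$. Set $Y=\operatorname{tri}_A(D+\psi)$, so that $Y\equiv D\pmod2$. The output slow parts are
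$$\theta(0a)=\frac{\theta(a0)+\theta(a1)+Y}2,\qquad \theta(1a)=\frac{\theta(a0)+\theta(a1)-Y}2 .$$
The *slope* is the derivative of $\operatorname{tri}_A$ at $D+\psi$. At a turning point the coin determines it.

Let $\chi_N$ be the law of $\mathrm{Bin}(N,\frac12)-N/2$. Given $A$, a value $y\equiv D\pmod2$ has probability $1/A$ if $|y|<A$, and $1/(2A)$ if $|y|=A$. Summing over $A$ gives
$$\Pr[Y=y]=g(y-\tfrac12)+g(y+\tfrac12)=2\chi_N(y).$$
So $Y$ has law $\chi_N$ conditioned on the parity of $D$. The slope is uniform and independent of $Y$.

For each $D$, Fact C gives a bijection from cold strings to pairs $(x,b)\in[T]\times\{\pm1\}$. Except with fault probability $O(m^{-15})$, the tag $x$ has value $Y$ under this conditioned law, and $b$ is the slope.

Store $b$. If $b=1$, the fast parts pass from $a0$ to $0a$ and from $a1$ to $1a$. If $b=-1$, they cross.

The tags $x$ of one switch layer go into a sum tree, its *switch tree*. Let $\Theta(p)$ be the sum of the slow parts of the input wires with prefix $p$. A node $p$ of height $j$ has the law $\chi_{2^jN}$ conditioned on the parity of $\Theta(p)$.

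We check the convolution requirement. Let $F(y)$ be the generating function of $\chi_{N'}$, where $N'=2^jN$. The two conditioned laws have generating functions $F(y)\pm F(-y)$. A product of two of them differs from the required $F(y)^2\pm F(-y)^2$ by $0$ or $\pm2F(y)F(-y)$. Since
$$F(y)F(-y)=\pm y^{-N'}(1-y^2)^{N'}/4^{N'},$$
the distance is at most $2^{-N'}$.

### 5.6 Good states

Let $j_0=O(\log k)$ be the least integer with $2^{j_0/2}\ge2k^2fB$. A state is *good* if:

- **(G1)** $\mathcal E$ holds and there is no fault.
- **(G2)** Every wire $e$ satisfies $|\theta(e)-\lfloor m/2^{|e|}\rfloor|\le G/2$, where $|e|$ is the length of its name.
- **(G3)** Every side-tree node of height $j_0$ has a value within $kfB\,2^{j_0/2}$ of the mean of its law.

All other states use the escape encoding.

In the *ideal experiment*, all unit tags and cold strings are independent and uniform. Let $F\ge0$ be any function of these inputs and the gates' tapes. Lemma 4 gives
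$$\mathbb E[F\mathbf 1_{\mathcal E}]\le O(\sqrt m)\ \mathbb E_{\rm ideal}\big[F\cdot\mathbf 1\{\text{the unit values sum to }|S|\}\big].\tag{2}$$

**Lemma 5.** The state is good with probability $1-O(m^{-5})$.

*Proof.* Every step is a bijection whose parameters are fixed by earlier layers, and every gate receives a fresh cold string. In the ideal experiment, the fast parts in each layer are therefore independent and uniform. So are the input tags of each tree, given its laws.

There are $O(m)$ steps, so the ideal probability of a fault is $O(m^{-14})$. By Hoeffding's inequality, (G3) fails with ideal probability $e^{-\Omega(k^2)}$. Both bounds transfer by (2).

For (G2), let $X_j(p)$ be the total load of the wires in layer $j$ with prefix $p$. A merge layer leaves this quantity unchanged. A switch layer gives
$$X_j(0p),\ X_j(1p)=\tfrac12\Big(X_{j-1}(p)\pm\sum_{a\text{ extends }p}\delta_a\Big),$$
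where $\delta_a=Y_a+b_a\,(r(a0)-r(a1))$.

Given the earlier layers, the $\delta_a$ are independent and bounded by $N$. They have mean zero, up to the negligible sampling error of Section 5.5. Hence, except with probability $e^{-\Omega(k^2)}$, every such sum with $t$ terms has absolute value at most $kN\sqrt t$.

Now unroll the recurrence for a wire $e$ with $|e|=\ell$. After going back through $i$ switch layers, the coefficient is $2^{-i}$ and the prefix has length $\ell-i$. Wire names there have length at most $\ell+i+\varphi$, so the prefix covers at most $f4^i$ wires. Each switch layer thus contributes at most $kN\sqrt f$.

The unrolling ends in one of two ways.

- The prefix becomes empty. The remaining term is $|S|/2^\ell$.
- We reach the first layer. The remaining term is $2^{-i}$ times the key count of at most $f4^i$ blocks. This count is hypergeometric with mean $m2^{i-\ell}\pm O(1)$. It deviates by at most $k\sqrt{f4^iL\lambda}$, except with probability $e^{-\Omega(k^2)}$.

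Altogether,
$$|X(e)-m/2^\ell|=O\big(k^2N\sqrt f+k\sqrt{fL\lambda}\big)=o(G).$$
Since $0\le r(e)<B$, condition (G2) follows. ∎

The *route* of an operation starts at the entry gate of its key's block. It passes through each merge gate to the output, and through each switch in the same way as the fast part.

**Lemma 6.** The following hold for the state before an operation, and for the state after it.

(a) Given any state in $\mathcal E$, the route uses a given wire $e$ with probability $O(2^{-|e|})$.

(b) The probability that $\mathcal E$ holds and the route's first wire has $r\in\{0,B-1\}$ is $O(1/B)$.

(c) In each round, the set $I$ of the route's merge gate satisfies $\mathbb E[\mathbf 1_{\mathcal E}/|I|]=O(1/B)$.

*Proof.* On $\mathcal E$, each block holds at most a constant multiple of its share of the keys, and likewise of the non-keys. Switches act as permutations, so all wires of a layer are reached from equally many blocks. This proves (a).

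For (b) and (c), fix the gates' tapes and consider the ideal experiment. Given all earlier layers, each $\kappa$ and each switch bit is uniform. So the conditional law of a layer's fast parts depends only on the previous layer's fast parts. The entry tags $x'$ are therefore independent of all fast parts.

Without faults, the unit values sum to $\sum q_\mu(x')+\sum r$, summed over the first layer. Up to negligible error, the law of $\sum q_\mu(x')$ has a binomial factor of variance $\Omega(m)$. Its point probabilities are thus $O(m^{-1/2})$. For any $F\in[0,1]$ that depends only on the fast parts and the gates' tapes, (2) now gives
$$\mathbb E[F\mathbf 1_{\mathcal E}]=O\big(\mathbb E_{\rm ideal}[F]+m^{-5}\big).$$

At a fixed gate, the ideal probability in (b) is $2/B$. The ideal expectation of $1/|I|$ is $(2B-1)/B^2$, because each of the $2B-1$ possible sums $r_i+r_j$ has probability $|I|/B^2$. Averaging over the gates of a layer using (a) proves both claims. ∎

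## 6. Storing the symbols in full buffers

Assume the state is good. We build two copies of the following system. One holds the $P$-symbols and uses the upper signs. The other holds the $Q$-symbols and uses the lower signs.

Define virtual arrays with these lengths:

| Array | Length |
|---|---|
| fast array of wire $e$ | $B^2\pm r(e)$ |
| slow array of wire $e$ | $G\pm(\theta(e)-\lfloor m/2^{\lvert e\rvert}\rfloor)$ |
| side array of a merge gate | $fB\pm\sigma$ |
| last array | $1\pm(\lvert S\rvert-m)$ |

A *junction* has input arrays, output arrays and a buffer of physical *slots*. Its sources are the input positions, named by input port and index. Its targets are the slots and the output positions. An independent instance of Fact B matches sources to targets. The junctions are as follows.

1. In each block, an $f$-ary tree of junctions without slots combines the unit arrays into one array. This tree has constant depth.
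2. An *entry junction* takes that array and outputs the fast and slow arrays of the block's wire.
3. Each merge gate has two junctions. Its *fast junction* takes the $f$ incoming fast arrays and outputs the outgoing fast array and the side array. Its *slow junction* takes the $f$ incoming slow arrays and the side array, and outputs the outgoing slow array.
4. Each crossbar has one junction without slots, from its $f$ incoming slow arrays to its $f$ outgoing slow arrays. Fast arrays simply follow the switch bits.
5. A *collector* without slots combines the slow arrays of the last layer. A *final junction* takes the result and the last layer's fast arrays, and outputs the last array. That array is kept in two spare slots, padded with zeros.

At every junction, the input length minus the output length is a nonnegative number independent of the state. We take it as the number of slots. For example, it is $(f-1)B^2-fB$ at a fast junction, and at least $(f-1)G$ at a slow junction. At an entry junction it is $\Theta(L\lambda)$. Thus every matching is a bijection and **every buffer is exactly full**.

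Every junction has $\operatorname{poly}(k)$ sources. The lengths above and (G2) also give:

- **(J1)** At a fast junction, an $O(1/B)$ fraction of the targets lie in the side array. At an entry junction, an $O(1/B)$ fraction lie in the slow array.
- **(J2)** At a slow junction, at most a $3/f$ fraction of the targets lie in the output array.

To *trace* a position is to follow the matchings from it until a slot is reached. Each symbol of a unit is stored in the slot reached from its position.

**Space.** Store the $P$-slots and the $Q$-slots by Fact A. Store what remains of the digits in the same way. The digits use $O(1)$ different alphabets, and accessing one takes $O(k)$ probes. The control network occupies exactly as many bits as the unit tags and cold strings. One more bit stores $|S|$.

The total is
$$\sum_{\text{units}}\log(TH)+(m-Ms^-)\log P+(Ms^+-m)\log Q+O(w).$$
Substituting the definition of $H^*$ turns this into
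$$-u\log(1-d)+m\log(P/Q)+O(w).$$
Finally,
$$\binom umV^m(1-d)^u(Q/P)^m=\Pr[\mathrm{Bin}(u,d)=m]=\Theta(m^{-1/2}).$$
So the space is $\mathrm{OPT}(u,m)+O(w)$. The memory depends only on the tape and the contents.

## 7. Decoding and queries

**Lemma 7.** In a good state, the inputs, outputs and cold string of any gate can be decoded in $O(k^3)$ probes. So can the array lengths at any junction. Consequently any trace costs $O(k^4)$ probes.

*Proof.* Let $\Theta_j(p)$ be the sum of the slow parts in layer $j$ under the prefix $p$. We compute these sums for all prefixes of one wire name, and for their siblings, by recursion on $j$.

- In the first layer they are values of the entry tree.
- After a merge layer, $\Theta_j(p)=\Theta_{j-1}(p)+v(p)$, where $v(p)$ is the side-tree value.
- After a switch layer, $\Theta_j(0p)$ and $\Theta_j(1p)$ equal $(\Theta_{j-1}(p)\pm v(p))/2$, where $v(p)$ is the switch-tree value. The sums $\Theta_{j-1}$ also supply the laws needed to read this tree.

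Each layer needs one path from the previous layer and one path in its own tree. So any slow part costs $O(k^2)$ probes.

To find a fast part, follow its wire to the last layer, where the fast part is explicit, and then work backwards. At a merge gate, $\sigma$ and $\eta$ give the record. Together with the output $r$, the record gives $r_i+r_j$. Inverting Step 1 with $\kappa'$ then gives $\kappa$ and all input fast parts. This costs $O(k^2)$ probes in total.

A gate or junction involves $O(k)$ wires. Once they are known, inverting the gate's bijections recovers its cold string. For an entry gate it also recovers the block's root tag, which gives access to the counts inside the block. Finally, a trace visits $O(k)$ junctions. ∎

Call the following junctions *near*: those above the operation's unit within its block, that block's entry junction, the fast junctions on the route, and the final junction.

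**Lemma 8.** In a good state, the following can be decoded at an expected cost of $O(k)$ probes:

- the unit's tag, and all data of its block's entry gate;
- $\sigma$, $\kappa$ and the input fast parts of every merge gate on the route;
- the array lengths at all near junctions.

*Proof.* Following the route takes $O(k)$ probes. The backward pass from Lemma 7 takes $O(1)$ probes per merge gate, apart from reading $\sigma$. We show that $\sigma$ can be read in $O(\log k)$ expected probes. This is immediate if the side tree has height at most $j_0$.

Otherwise we use monotonicity. The children of a side-tree node have a common log-concave law $\nu$. Given their sum $s$, the first has law proportional to $\nu(i)\nu(s-i)$. The ratio $\nu(s+1-i)/\nu(s-i)$ is nondecreasing in $i$, so this law increases stochastically with $s$. The same holds for the second child. Hence both $\operatorname{split}_p(s,\rho)$ and $s-\operatorname{split}_p(s,\rho)$ are nondecreasing in $s$.

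Fix the stored tags $\rho_p$ in a subtree of height $j_0$. Its $2^{j_0}$ bottom values are then nondecreasing integer functions of its root value $s$, and they sum to $s$.

Read the $j_0$ stored tags above the desired gate. Compute the gate's value for the smallest and for the largest possible $s$ allowed by (G3). If the two answers agree, they equal $\sigma$. Otherwise, read the whole path in $O(k)$ probes.

The two extreme values of $s$ differ by at most $2kfB\,2^{j_0/2}\le2^{j_0}/k$. So the answers disagree for at most a $1/k$ fraction of the gates. By Lemma 6(a), the expected cost is $O(\log k)$ per round, and $O(k)$ overall.

Next read one path of the entry tree, invert the entry gate, and descend the block's tree. The junctions inside the block need $O(f+\log k)$ further probes. For the final junction, read the fewer than $k$ last fast parts. They and $|S|$ determine the length of the collector's output. ∎

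**Queries.** Use Lemma 8, read the unit's digit, and trace its $O(k)$ symbols. If the unit is a donor, which has probability $O(k/L)$, recover its cold string by Lemma 7. This determines the unit's contents.

The matchings are independent of the control network and of each other. So a trace that enters a junction receives a uniform target. If it stays within near junctions, it costs only the $O(1)$ probes of the slot access. By (J1), it leaves them with probability $O(k/B)$. Its expected cost is therefore
$$O(1)+O(k/B)\cdot O(k^4)=O(1).\tag{3}$$
Escaped states contribute $O(m\cdot m^{-5})$. A query thus takes $O(k)$ expected probes.

## 8. Updates

### 8.1 The algorithm

All reads refer to the old memory. Writes are postponed to the end.

**Step 1: the unit.** Decode the unit as in a query and compute its new code.

**Step 2: the control network.** Update the block's tree, its entry gate and the entry tree, in $O(k)$ probes. Then visit, in layer order, every other gate whose inputs or cold string have changed. Along each changed wire, carry the change in load and the old and new fast parts.

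Two kinds of visit to a gate on the route with an unchanged cold string are *cheap*.

- At a switch whose input slow parts are unchanged, nothing stored changes.
- At a merge gate, Lemma 8 lets us compute the new $\kappa$, $r$ and record. If $\sigma$ and the output slow part are unchanged, only $\kappa'$ and $\eta$ are rewritten.

A cheap visit costs $O(1)$ probes. Any other visit uses Lemma 7 and rewrites the gate's path in its sum tree, in $O(k^3)$ probes. The new prefix sums are the old ones plus changes already computed. Laws in a switch tree change only on the paths of switches visited in this way.

These visits check every goodness condition that could have changed. If the old or new state is not good, we read and rewrite everything. By Lemma 5, this contributes $o(1)$ to the expected cost. From now on we count only executions in which both states are good.

**Step 3: the symbols.** Call a position or slot *touched* if one of the following holds.

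- It belongs to the updated unit.
- It is a target that exists in only one state, or that has different partners in the two states.
- It lies in a fast array that feeds different input ports in the two states.

Trace every touched position in each state in which it exists. Read the old slots reached, and rewrite the new slots reached.

To see that this suffices, consider the new trace of any symbol. If it contains nothing touched, then the symbol and its slot are unchanged. Otherwise, let $y$ be its first touched position.

If $y$ belongs to the updated unit, we know the symbol. If not, the predecessor of $y$ carried the same symbol in the old state. That predecessor's old partner is touched, so we have read the symbol. Since all touched positions are traced, we can tell which one comes first on each trace.

### 8.2 Ordinary updates

Consider a switch with an unchanged cold string, whose input difference changes from $D$ to $D'$. Say that it *folds* if $D\ne D'$ and the closed interval between $D+\psi$ and $D'+\psi$ contains a turning point. If it does not fold, then its bit $b$ is unchanged, and the changes in the slow parts follow the same permutation as the fast parts.

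An update is *ordinary* if its unit is not a donor and no switch folds. In an ordinary update, only the wires on the route change. Each of their loads changes by the same $\epsilon=\pm1$.

Say that an entry or merge gate on the route *jumps* if its output slow part changes. Such a change has size at most $B$.

**Lemma 9.** For each $j$, the probability that the update is ordinary and the $j$-th merge gate on the route jumps is $O(1/B)$. The same holds for the entry gate, which we number $0$.

*Proof.* Let $p_j$ be the probability that all of the following hold: gate $j$ jumps, both states are in $\mathcal E$, the unit is not a donor, and no fault or fold occurs up to that gate. It suffices to bound $p_j$.

At the entry gate, the window shifts by one. The minimizer changes only if the old minimizer leaves the window or the new one has just entered it. Then $r\in\{0,B-1\}$ in one of the two states. By Lemma 6(b), $p_0=O(1/B)$.

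At a merge gate, the output slow part satisfies $\theta+z\equiv\kappa-r\pmod T$. So the gate jumps exactly when the minimizer of $h$ on the interval $\kappa-I$ changes. The update adds $\epsilon$ to $\kappa$. There are three cases.

- If the route enters through an undesignated input, then $I$ is unchanged.
- If it enters through a designated input and the previous gate did not jump, then each endpoint of $I$ moves by $0$ or $\epsilon$.
- Otherwise, the previous gate jumped and the route's input is designated.

In the first two cases, the old and new intervals $\kappa-I$ differ in at most two elements. The function $h$ is independent of both intervals, so the minimizer changes with probability at most $2/|I|$. The designated pair is independent of all earlier layers, so the third case has probability at most $(2/f)\,p_{j-1}$.

By Lemma 6(c),
$$p_j\le O(1/B)+(2/f)\,p_{j-1}.$$
Hence $p_j=O(1/B)$ for all $j$. ∎

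Now fix the two control states of an ordinary update with $Z$ jumps, and take expectations over the matchings.

*Control cost.* The value $\sigma$ of a merge gate changes only if that gate or the preceding one jumps. So each jump causes $O(\varphi)$ visits that are not cheap. Step 2 costs $O(k+BZ)$.

*Number of touched positions.* Away from jumps, only near junctions change, and their lengths change by $O(1)$. Fact B gives $O(\log k)$ touched targets at each, and $O(k)$ in total.

A jump changes lengths by $O(B)$ at $O(1)$ *affected* junctions. These belong to the jumping gate, to the crossbar after it, and to the next merge gate. In the last round, the collector and final junction replace the next merge gate. Each jump thus adds $O(B\log k)$ touched targets.

*Cost of tracing.* There are three kinds of touched position.

1. Slots, and positions that feed a near junction, cost $O(1)$ each in expectation, by (3).
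2. Consider the side or slow output array of an unaffected near junction. Its length is unchanged. By the symmetry noted after Fact B and by (J1), it contains $O(\log k/B)$ touched targets in expectation. Tracing them costs $O(k^4\log k/B)=O(1)$ per junction.
3. All other touched positions are targets of affected junctions. For each jump, decode all slow junctions, crossbar junctions and the collector that can be reached from the affected junctions within nine further rounds. There are $O(f^{11})$ of them, so this costs $O(f^{11}k^3)=O(B)$. By (J2), a trace gets beyond them with probability at most $(3/f)^9=O(k^{-4})$. Each such trace therefore costs $O(1)$ in expectation.

In total, the update costs $O(k+ZB\log k)$ beyond Step 1. There are $O(k/\log k)$ rounds, so Lemma 9 gives
$$\mathbb E[Z\cdot\mathbf 1_{\rm ordinary}]=O\Big(\frac{k}{B\log k}\Big).$$
Ordinary updates thus contribute $O(k)$ to the expected cost.

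### 8.3 The remaining updates

Give a wire the *weight* $|\Delta X|+B$ if its fast or slow part changes, and weight $0$ otherwise. Then $|\Delta\theta|$ is at most the weight. Let $W_j$ be the total weight of layer $j$, and let $W=\sum_jW_j$. If a fault occurs, set all weights from that point on to zero, since such executions are already accounted for.

Given the two control states, Steps 2 and 3 have expected cost $O(B^3W)$. Indeed, there are $O(W)$ visited gates, and the array lengths change by $O(W)$ in total. Each changed switch bit redirects at most two fast arrays, of length $O(B^2)$. So there are $O(B^2W)$ touched positions in expectation, and each costs $O(k^4)$.

We now bound how the weight grows. A merge gate with an unchanged cold string does not increase it. Neither does a switch with an unchanged cold string that does not fold.

At a fold, $|\Delta Y|\le|\Delta D|$. Writing $\Delta_0,\Delta_1$ for the changes of the input slow parts,
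$$|\Delta\theta(0a)|+|\Delta\theta(1a)|=\max\big(|\Delta_0+\Delta_1|,\,|\Delta Y|\big)\le|\Delta_0|+|\Delta_1|.$$
So a fold increases the weight by at most $4B$.

Because of its mask, a switch's cold string is uniform given the earlier layers of both states. Given $A$, the phase moves any fixed integer onto a turning point with probability at most $1/A$. By (1), a switch with input weight $\omega$ therefore folds with probability $O(\omega/\sqrt N)$. Thus
$$\mathbb E[W_{j+1}\mid\text{layers up to }j]\le\big(1+O(B/\sqrt N)\big)W_j .$$
If the unit is a donor, its one gate adds at most $O(N)$ further weight. Over all $O(k)$ layers, the growth factors multiply to $O(1)$.

*Donor updates* have probability $O(k/L)$ and conditional expected weight $O(kN)$. They contribute $O(k^2NB^3/L)=o(1)$.

*Other updates* have $W_j\le B+1$ until the first fold. So a fold occurs with probability $O(kB/\sqrt N)$. Conditioned on the history through the first fold, $\mathbb E[W]=O(kB)$. These updates contribute $O(k^2B^5/\sqrt N)=o(1)$.

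Every update therefore takes $O(k)=O(\log m)$ expected probes. This completes the proof of Proposition 3, and hence of Theorem 1. ∎
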